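\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Deciding global solvability on convex sets with limit polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
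In 1973, H\"ormander characterised the constant coefficient operators $P(D)$ that are surjective on the real analytic functions on a convex open set $\Omega\subset\R^n$. In 1990, Meise--Taylor--Vogt did the same for the operators with a continuous linear right inverse on $C^\infty(\Omega)$. Both answers are Phragm\'en--Lindel\"of principles, which quantify over all plurisubharmonic functions on a variety, and they have been translated into conditions on $P$ only in special cases. In this paper, we give such a translation for every operator and every convex open set, in any dimension. This includes half-spaces, slabs and cylinders with characteristic boundary. The criterion concerns the real zeros of the limits of $P$ under real translations and dilations, and it makes both problems decidable for semialgebraic $\Omega$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

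\section*{Introduction}

In 1971, De Giorgi and Cattabriga \cite{DGC71} proved that every non-zero constant coefficient operator is surjective on the space $\cA(\R^2)$ of real analytic functions. Piccinini \cite{Pic73} soon confirmed their conjecture that this fails on $\R^3$. An older question, due to L.~Schwartz, asks when the equation $P(D)f=g$ can be solved in $C^\infty(\Omega)$ with $f$ depending linearly and continuously on $g$.

For convex $\Omega$, these two problems were reduced by \cite{Hor73} and \cite{MTV90} to Phragm\'en--Lindel\"of principles on a complex hypersurface. It remained to determine which hypersurfaces satisfy them. For $\Omega=\R^n$, this was done for the first problem when $n\le4$ (\cite{Hor73,BMT04}) and for the second when $n\le 3$ (\cite{MTV90,BMT05}).

A boundary adds a second difficulty, which the wave polynomial $q=\zeta_1^2-\zeta_2^2-\zeta_3^2$ already displays. The operator $q(D)$ is surjective on $\cA(\Omega)$ for every convex $\Omega\subset\R^3$. Viewed as an operator in four variables, it remains surjective on $\cA(\R^4)$, but it is surjective on a half-space with normal $N$ only when $q(N)\ge0$. On $\R^n$ one has to prove that some constant is finite, whereas on a half-space one needs the \emph{sharp} constant in the direction $N$.

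In this paper, we solve both problems for all convex open sets.

\subsection{Our formalism: limit polynomials and tangent normals}

Let $\|\cdot\|$ be the Euclidean norm on the coefficients of polynomials. For a non-zero polynomial $f$, a point $\xi\in\R^n$ and $r>0$, put
\[
f^{\xi,r}(\zeta):=\frac{f(\xi+r\zeta)}{\|f(\xi+r\,\cdot)\|}.
\]
Let $P^{\mathrm{top}}$ be the principal part of $P$. We attach to $P$ two sets of \textbf{limit polynomials}:
\begin{align*}
\cL_{\mathrm{an}}(P)&:=\bigl\{\lim (P^{\mathrm{top}})^{\xi_j,r_j}:\ \xi_j\in\R^n,\ |\xi_j|=1,\ r_j\to0\bigr\},\\
\cL_{\mathrm{sm}}(P)&:=\bigl\{\lim P^{\xi_j,r_j}:\ \xi_j\in\R^n,\ r_j\to\infty\bigr\}.
\end{align*}

A \textbf{tangent normal} of $\Omega$ is the outer unit normal at a boundary point where $\Omega$ has only one supporting hyperplane. We write $\cN$ for the set of tangent normals. A non-zero polynomial $Q$ is \textbf{$\Omega$-admissible} if it has the following two properties.
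\begin{enumerate}[label=(\roman*)]
\item\label{dense} The real zeros of $Q$ are Zariski dense in its zero set $V(Q)\subset\C^n$.
\item\label{rooted} For all $N\in\cN$ and $x\in\R^n$, the polynomial $t\mapsto Q(x+tN)$ either vanishes identically or has only real zeros.
\end{enumerate}

\begin{mainthm}
Let $P\in\C[\zeta_1,\dots,\zeta_n]$ be non-constant and let $\Omega\subset\R^n$ be non-empty, open and convex.
\begin{enumerate}
\item $P(D)\colon\cA(\Omega)\to\cA(\Omega)$ is surjective if and only if every $Q\in\cL_{\mathrm{an}}(P)$ is $\Omega$-admissible.
\item $P(D)\colon C^\infty(\Omega)\to C^\infty(\Omega)$ has a continuous linear right inverse if and only if every $Q\in\cL_{\mathrm{sm}}(P)$ is $\Omega$-admissible.
\end{enumerate}
\end{mainthm}

\subsection{A hypersurface changes shape only finitely many times}

Let us explain why conditions on limits can suffice. We are given a bound for a plurisubharmonic function $u$ on a hypersurface $V$ at a large distance from a real point $\xi$, and we want a proportional bound at a much smaller distance. A compactness argument compares neighbouring distances, but it loses a little each time, and the number of steps is unbounded.

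The Newton polygon of the Taylor expansion at $\xi$ cuts the range of distances into a \emph{bounded} number of intervals, on each of which $V$ is close to a fixed cone. We cross each interval in a single step, along an annulus in $V$ that shadows a complex line of the cone.

Two kinds of lines are used. Along generic real lines of the cone, the annuli have (almost) real points over the real axis. This yields a bound $u\lesssim|\im\zeta|$ with some constant. The sharp constant requires the line $\C N$ itself. This line need not be generic, and $V$ may be very singular along it, so the corresponding annuli are branched and need not be real. We show that their distance from being real is summable over all dyadic distances, and the first bound then controls the error.

\subsection{Overview of the paper}
Section~\ref{sec:limits} collects the facts we need on limit polynomials. In Section~\ref{sec:PL}, we recall the Phragm\'en--Lindel\"of principles and reduce them to two estimates, which are proved in Sections~\ref{sec:A} and~\ref{sec:B}. Section~\ref{sec:nec} proves that admissibility is necessary. Section~\ref{sec:ex} contains consequences, examples and a comparison with earlier work.

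\subsection*{Conventions}
We put $D=-i\partial$. We assume $n\ge2$, since for $n=1$ all the conditions in the Main Theorem hold. The letters $K,K',K''$ denote non-empty compact convex sets, and $H_K(\eta)=\max_{x\in K}\langle x,\eta\rangle$. We abbreviate ``plurisubharmonic'' to ``\textbf{psh}'', and we allow the constant $-\infty$, which is also the value of an empty maximum. We pass to subsequences without changing notation. The letter $C$ denotes constants independent of the index $j$ of a sequence.

\section{Limit polynomials and scales}\label{sec:limits}

\subsection{Definitions and first properties}
We treat the two halves of the Main Theorem together.

\begin{definition}[The two cases]
In the \textbf{analytic case}, let $p=P^{\mathrm{top}}$, and call a sequence $(\xi_j,r_j)$ in $\R^n\times\R_{>0}$ \textbf{allowed} if $|\xi_j|\to1$ and $r_j\to0$. In the \textbf{smooth case}, let $p=P$, and call the sequence allowed if $r_j\to\infty$. In either case, $V:=V(p)$, and $\cL$ is the set of limits of $p^{\xi_j,r_j}$ along allowed sequences.
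\end{definition}

Thus $\cL$ is $\cL_{\mathrm{an}}(P)$ (by homogeneity) or $\cL_{\mathrm{sm}}(P)$.

\begin{remark}\label{rem:hurwitz}
Hurwitz's theorem has two consequences which we use freely.

First, if $p^{\xi_j,r_j}\to Q$, then the varieties $V_j:=(V-\xi_j)/r_j$ converge to $V(Q)$. That is, they accumulate only on $V(Q)$, and every point of $V(Q)$ is a limit of points of $V_j$. Admissibility depends only on $V(Q)$. We may therefore replace $p$ by its square-free part, and we do so from now on. We put $m:=\deg p$.

Second, if $Q$ is $\Omega$-admissible, then \ref{rooted} also holds for $N$ in the closure of $\cN$.
\end{remark}

Note also that \ref{dense} makes $V(Q)$ stable under complex conjugation.

\begin{lemma}\label{lem:loj}
There are $C,a>0$ such that
\[
\dist(p^{\xi,s},\cL)\le
\begin{cases}
Cs^{a}&\text{for $|\xi|=1$ and $s\le1$, in the analytic case,}\\
Cs^{-a}&\text{for $\xi\in\R^n$ and $s\ge1$, in the smooth case.}
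\end{cases}
\]
\end{lemma}
\begin{proof}
By the Tarski--Seidenberg theorem, $\cL$ is semialgebraic. Hence so is the bounded function $s\mapsto\sup_\xi\dist(p^{\xi,s},\cL)$. The polynomials of degree at most $m$ and norm $1$ form a compact set, so this function tends to $0$ as $s\to0$, respectively $s\to\infty$. A semialgebraic function of one variable which tends to $0$ does so at least as fast as some power; see \cite[Chapter 2]{BCR98}.
\end{proof}

The next lemma is a classical fact on hyperbolic polynomials.

\begin{lemma}\label{lem:hyp}
Let $q(t,\lambda)\ne0$ be a polynomial in two variables. Suppose that for each real $\lambda$, the polynomial $q(\cdot,\lambda)$ vanishes identically or has only real zeros. Write $q=\lambda^\kappa q_1$ with $q_1(\cdot,0)\neq0$. Then $q_1(\cdot,0)$ has only real zeros, and the lowest homogeneous part of $q_1$ is not divisible by $\lambda$.
\end{lemma}
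\begin{proof}
The first claim follows from Hurwitz's theorem. Let $d$ be the order of $q_1(\cdot,0)$ at $0$. The $d$ roots $t(\lambda)$ which tend to $0$ with $\lambda$ are Puiseux series. If one of them has leading term $c\lambda^\nu$, then all the numbers $ce^{i\pi\nu l}$ with $l\in\mathbb Z$ are real, so $\nu$ is an integer. Hence all these roots are $O(\lambda)$. By Weierstrass preparation, the lowest homogeneous part of $q_1$ has degree $d$ and contains $t^d$.
\end{proof}

\subsection{The Newton polygon picture}
A \textbf{scale} is a sequence $r=(r_j)$ of positive numbers. We write $r\ll R$ if $r_j/R_j\to0$. Fix real points $\xi_j$ and a non-zero polynomial $f$, and expand
\[
f(\xi_j+\zeta)=\sum_{l=0}^{\deg f} c_{j,l}F_{j,l}(\zeta),
\]
where $c_{j,l}\ge0$ and $F_{j,l}$ is homogeneous of degree $l$ and norm $1$. After passing to a subsequence, $F_{j,l}\to F_l$ for each $l$. We call the $F_l$ the \textbf{limit forms} of $f$.

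\begin{definition}
Let $r\ll R$. We say that $f$ is \textbf{conical between $r$ and $R$}, with \textbf{dominant form} $F_k$, if $c_{j,l}s_j^l=O(c_{j,k}s_j^k)$ for all $l$, both for $s=r$ and for $s=R$.
\end{definition}

Use the condition at $r$ for $l<k$, and at $R$ for $l>k$. For complex $t$ with $r_j\le|t|\le R_j$, we obtain the coefficientwise estimate
\begin{equation}\label{eq:cone}
\frac{f(\xi_j+t\zeta)}{c_{j,k}\,t^k}=F_{j,k}(\zeta)+O\Bigl(\frac{r_j}{|t|}+\frac{|t|}{R_j}\Bigr).
\end{equation}
In particular, $f^{\xi_j,s_j}\to F_k$ whenever $r\ll s\ll R$. The same comparison shows that the lowest homogeneous part of any limit of $f^{\xi_j,R_j}$ is a multiple of $F_k$.

\begin{lemma}\label{lem:chain}
Let $y\ll\rho$ be scales, and let finitely many non-zero polynomials be given. After passing to a subsequence, there is a finite chain of scales $y\ll\dots\ll\rho$ such that each polynomial is conical between any two consecutive members.
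\end{lemma}
\begin{proof}
We may assume that each $c_{j,l}$ vanishes for all $j$ or for none. Any two non-zero terms $c_{j,l}s^l$ and $c_{j,l'}s^{l'}$ of the same polynomial agree at exactly one $s>0$. This gives finitely many scales, to which we add $y$ and $\rho$. Pass to a subsequence along which all their ratios converge in $[0,\infty]$. Call two of them equivalent if the limit is finite and non-zero. Keep $y$, $\rho$, and one member of each class in between.

For consecutive $r\ll R$, no two terms cross on $[Cr_j,R_j/C]$ if $C$ and $j$ are large. Hence, for each polynomial, a single term is the largest on this whole interval. We may assume that its degree is independent of $j$.
\end{proof}

\section{Phragm\'en--Lindel\"of principles and solvability}\label{sec:PL}

\subsection{Plurisubharmonic functions on $V$}
A function $u\colon V\to[-\infty,\infty)$ is \textbf{psh on $V$} if it is locally bounded above, psh on the regular locus, and equal at each singular point to its upper limit from the regular locus. Restrictions of psh functions on $\C^n$ are examples. We need two standard facts.

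\begin{lemma}\label{lem:psh}
Let $u$ be psh on $V$.
\begin{enumerate}
\item Let $\zeta_0,e\in\C^n$, and let $\mathbb D\subset\C$ be a disc such that $p(\zeta_0+\lambda e)\ne0$ for $\lambda\in\partial\mathbb D$. Then
$\zeta\mapsto\max\{u(\zeta+\lambda e):\lambda\in\mathbb D,\ \zeta+\lambda e\in V\}$
is psh near $\zeta_0$.
\item Let $O$ be a bounded open subset of a complex affine subspace $E$ of dimension at least $2$, and let $h$ be pluriharmonic on $O$. If $\limsup(u-h)\le0$ along $V\cap O$ at every point of $\partial O$, then $u\le h$ on $V\cap O$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Off a nowhere dense analytic set, the roots $\lambda$ are simple and holomorphic in $\zeta$, so the function is psh there. It is locally bounded above, and on the exceptional set it equals its upper limit from the complement. Hence it is psh.

(2) The function $u$ induces a psh function $\tilde u$ on the normalisation of $V$, and $u(\zeta)$ is the maximum of $\tilde u$ over the preimages of $\zeta$. The preimage of $E$ has dimension at least $\dim E-1\ge1$ at each of its points. So each point of $V\cap O$ is the centre of a non-constant analytic disc in $V\cap O$ on which $u$ dominates a subharmonic function, with equality at the centre. Thus $u-h+\eps|\zeta|^2$ has no finite local maximum on $V\cap O$. Now let $\eps\to0$.
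\end{proof}

We write $\omega(t):=\frac2\pi\arg\frac{1+t}{1-t}$. This function is harmonic on the upper half of the unit disc, with boundary values $1$ on the semicircle and $0$ on the diameter. It satisfies
\begin{equation}\label{eq:omega}
0\le\omega(t)\le C|t|,\qquad\lim_{T\to\infty}T\omega(t/T)=\tfrac4\pi\im t.
\end{equation}

\subsection{The two principles}

\begin{definition}[Phragm\'en--Lindel\"of principle]
In the analytic case, $\mathrm{PL}(\Omega)$ is the following statement. For each $K\subset\Omega$ there are $K'\subset\Omega$ and $\delta>0$ such that every psh function $u$ on $\C^n$ with
\[
u\le H_K(\im\zeta)+\delta|\zeta|\ \text{ on }\C^n,\qquad u\le0\ \text{ on }V\cap\R^n
\]
satisfies $u\le H_{K'}(\im\zeta)$ on $V$.

In the smooth case, $\mathrm{PL}(\Omega)$ is the following statement. For each $K\subset\Omega$ there is $K'\subset\Omega$, and then for each $K''\subset\Omega$ there is $B>0$, such that every psh function $u$ on $V$ with
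\[
u\le H_K(\im\zeta)+O(\log(2+|\zeta|)),\qquad u\le H_{K''}(\im\zeta)\qquad\text{on }V
\]
satisfies $u\le H_{K'}(\im\zeta)+B\log(2+|\zeta|)$ on $V$.
\end{definition}

\begin{theorem}[{\cite[Section 1]{Hor73}, \cite[Section 4]{MTV90}}]\label{thm:known}
The operator $P(D)$ is surjective on $\cA(\Omega)$ if and only if $\mathrm{PL}(\Omega)$ holds in the analytic case. It has a continuous linear right inverse on $C^\infty(\Omega)$ if and only if $\mathrm{PL}(\Omega)$ holds in the smooth case.
\end{theorem}

Depending on the convention for the Fourier transform, $V$ has to be replaced by $-V$ here. This does not affect us, because admissibility is invariant under $\zeta\mapsto-\zeta$. The Main Theorem is therefore equivalent to the following.

\begin{theorem}\label{thm:PL}
In either case, $\mathrm{PL}(\Omega)$ holds if and only if every $Q\in\cL$ is $\Omega$-admissible.
\end{theorem}

\subsection{Which estimates are needed?}
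Fix $K\subset\Omega$.

\begin{definition}[Test function]
Let $\delta>0$. A psh function $u$ on $V$ is a \textbf{test function of size $(\delta,M)$} if:
\begin{itemize}
\item in the analytic case, $M=0$, $u\le H_K(\im\zeta)+\delta|\zeta|$ on $V$, and $u\le0$ on $V\cap\R^n$;
\item in the smooth case, $M\ge1$, the function $u-H_K(\im\zeta)-\delta|\zeta|$ is bounded above on $V$, and $u\le M|\im\zeta|$ on $V$.
\end{itemize}
\end{definition}

Consider the following two properties.
\begin{enumerate}[label=(\Alph*)]
\item\label{A} There is $A>0$ such that every test function of size $(1/A,M)$, for any $M$, satisfies $u\le A(|\im\zeta|+M^2)$ on $V$.
\item\label{B} For each $\eps>0$ there is $\delta>0$ such that every test function of size $(\delta,M)$, for any $M$, satisfies
\[
u(\xi+iyN)\le(H_K(N)+\eps)\,y+M^3/\delta
\]
whenever $\xi\in\R^n$, $y\ge0$, $N\in\cN$ and $\xi+iyN\in V$.
\end{enumerate}
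Property \ref{B} only concerns points whose imaginary part is exactly parallel to a tangent normal. Since $V$ is a hypersurface, this is enough.

\begin{proposition}\label{prop:reduction}
If \ref{A} and \ref{B} hold for every $K\subset\Omega$, then $\mathrm{PL}(\Omega)$ holds.
\end{proposition}
\begin{proof}
Choose $\eps>0$ such that the closed $3\eps$-neighbourhood of $K$ lies in $\Omega$. Enlarge $A$ so that $A\ge\max_K|x|$. Take $\delta$ as in \ref{B}, small enough that $\delta\le1/A$ and $n^2\delta\le\eps$. For a unit vector $N$, put $c(N):=H_K(N)+\eps$ if $N\in\cN$, and $c(N):=A$ otherwise. Define
\[
K':=\{x:\langle x,N\rangle\le c(N)+\eps\text{ for all unit vectors }N\}.
\]
This set is compact and contains $K$. The closure of $\Omega$ is the intersection of its tangent half-spaces \cite[Theorem 18.8]{Roc70}, so it contains the $\eps$-neighbourhood of $K'$. Hence $K'\subset\Omega$.

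Let $u$ be a test function of size $(\delta,M)$, and put $B:=AM^2+M^3/\delta$. We claim that for linearly independent unit vectors $N_1,\dots,N_k$, real $\xi$ and $y_l\ge0$,
\begin{equation}\label{eq:convexify}
u\Bigl(\xi+i\sum_{l} y_lN_l\Bigr)\le\sum_{l}\bigl(c(N_l)+k^2\delta\bigr)y_l+B
\end{equation}
whenever the point lies in $V$. For $k=1$, this follows from \ref{A} and \ref{B}. For $k\ge2$, consider
\[
f(t):=u\Bigl(\xi+\sum_l t_lN_l\Bigr)-\sum_l\bigl(c(N_l)+(k-1)^2\delta\bigr)\im t_l-B
\]
at those $t\in\C^k$ with all $\im t_l\ge0$ for which the point lies in $V$. By induction, $f\le0$ if some $t_l$ is real. Since $H_K$ is sublinear and $H_K\le c$, we also have $f\le\delta kT+O(1)$ if all $|t_l|\le T$. Lemma~\ref{lem:psh}(2), applied to a product of half-discs, gives
\[
f(t)\le(\delta kT+O(1))\sum_l\omega(t_l/T).
\]
Let $T\to\infty$ and use \eqref{eq:omega}. As $4k/\pi\le2k-1$, this proves \eqref{eq:convexify}.

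The function $H_{K'}$ is the largest sublinear function that is at most $c+\eps$ on the unit sphere. So $H_{K'}(\eta)$ is the infimum of $\sum(c(N_l)+\eps)y_l$ over all decompositions $\eta=\sum y_lN_l$ with $y_l\ge0$. Linearly independent $N_l$ suffice here, because a bounded linear programme has a basic optimal solution. Hence $u\le H_{K'}(\im\zeta)+B$ on $V$.

In the analytic case $B=0$. In the smooth case, the functions occurring in $\mathrm{PL}(\Omega)$ are test functions with $M=\max(1,\max_{K''}|x|)$, so $B$ does not depend on $u$.
\end{proof}

We prove both \ref{A} and \ref{B} by contradiction, starting from the following normalisation.

\begin{lemma}\label{lem:setup}
Let $u_j$ be test functions of size $(\delta_j,M_j)$ with $\delta_j\to0$. Let $\zeta_j=\xi_j+iy_jN_j\in V$, where $\xi_j$ is real, $N_j$ is a real unit vector and $y_j>0$. Suppose that $M_j=o(y_j)$, and that $u_j(\zeta_j)\ge(H_K(N_j)+\eps)y_j$ for some $\eps>0$.

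In the analytic case, dilations allow us to assume $|\xi_j|=1$. Then, in either case, there is a scale $\rho\gg y$ such that $(\xi_j,s_j)$ is allowed whenever $y_j\le s_j\le\rho_j$, and such that for each fixed $T$,
\begin{equation}\label{eq:top}
u_j(\zeta)\le H_K(\im\zeta)+o(\rho_j)\qquad\text{uniformly for }\zeta\in V,\ |\zeta-\xi_j|\le T\rho_j.
\end{equation}
\end{lemma}
\begin{proof}
In the analytic case, $\eps y_j\le\delta_j(|\xi_j|+y_j)$, so $y_j=O(\delta_j|\xi_j|)$. The variety $V$ is a cone, and $u(s\zeta)/s$ is a test function of the same size as $u$ for $s>0$. So we may assume $|\xi_j|=1$, and we take $\rho_j=\sqrt{\delta_j}$.

In the smooth case, $y_j\to\infty$ because $M_j\ge1$. Choose $C_j\ge0$ with $u_j\le H_K(\im\zeta)+\delta_j|\zeta|+C_j$, and take $\rho_j=j(y_j+|\xi_j|+C_j)$.
\end{proof}

\section{The linear estimate}\label{sec:A}

The goal of this section is the following.

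\begin{proposition}\label{prop:A}
If every $Q\in\cL$ satisfies \ref{dense}, then \ref{A} holds.
\end{proposition}

\subsection{Reduction to one conical interval}
Suppose that \ref{A} fails. Then there are test functions $u_j$ of size $(1/j,M_j)$ and points $\zeta_j=\xi_j+iy_jN_j\in V$ with
\[
u_j(\zeta_j)>j(y_j+M_j^2).
\]
This forces $y_j>jM_j$ in both cases, so Lemma~\ref{lem:setup} applies. We replace $u_j$ by $\max(u_j,0)$ and define, for $s\ge y_j$,
\[
\mu_j(s):=\max\{u_j(\zeta):\zeta\in V,\ |\zeta-\xi_j|\le s\}.
\]
Then $\mu_j(y_j)>jy_j$, whereas $\mu_j(\rho_j)=O(\rho_j)$ by \eqref{eq:top}.

Choose a real unit vector $e$ at which no limit form of $p$ vanishes. In particular, the principal part of $p$ does not vanish at $e$. Take real orthonormal coordinates $\zeta=(z,\lambda)\in\C^{n-1}\times\C$ with $e=(0,1)$. Let $\Delta(z)\ne0$ be the discriminant of $p$ with respect to $\lambda$, and apply Lemma~\ref{lem:chain} to $p$ and $\Delta$. Along a subsequence, some consecutive scales $r\ll R$ of the chain satisfy
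\begin{equation}\label{eq:jump}
\mu_j(R_j)=O(R_j),\qquad\mu_j(r_j)/r_j\to\infty.
\end{equation}
We shall show that this is impossible.

Let $Q$ and $\Delta_0(z)$ be the dominant forms of $p$ and $\Delta$ between $r$ and $R$. Then $Q\in\cL$. Moreover, $Q(0)=0$, because $|\zeta_j-\xi_j|=O(r_j)$. Let $G$ be the set of $z\ne0$ at which neither $\Delta_0$ nor the discriminant of the square-free part of $Q$ vanishes, and put
\[
X:=V(Q)\cap(G\times\C).
\]
This is a smooth quasi-projective variety, stable under $\C^*$, and a finite unbranched cover of $G$. By \ref{dense}, each of its components has real points. Near a real point, $X$ is the graph of a function $\lambda=g(z)$ with real Taylor coefficients. In particular, the real points of each component are not pluripolar in it.

\subsection{Annuli along generic real lines}
Fix a real point $(z_0,\lambda_0)\in X$. Choose $\eta>0$ such that $\lambda_0$ is the only zero of $Q(z_0,\cdot)$ with $|\lambda-\lambda_0|\le\eta$. Put
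\[
Z_j(t):=V\cap\{\xi_j+t(z_0,\lambda):|\lambda-\lambda_0|<\eta\},\qquad v_j(t):=\max_{Z_j(t)}u_j.
\]
By \eqref{eq:cone} and Lemma~\ref{lem:psh}(1), $v_j$ is subharmonic near the annulus $\Lambda r_j\le|t|\le R_j/\Lambda$, provided that $\Lambda$ and $j$ are large.

\begin{lemma}\label{lem:real}
There are constants $\Lambda$ and $c$, with $c=0$ in the analytic case, such that $|\im\zeta|\le c$ on $Z_j(t)$ for all large $j$ and all real $t$ in this annulus.
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, there are real $t_j$ with $r\ll(|t_j|)\ll R$ and points $\xi_j+t_j(z_0,\lambda_j)\in Z_j(t_j)$ such that $h_j:=|t_j\im\lambda_j|$ is positive, and tends to infinity in the smooth case.

Apply \eqref{eq:cone} to $\Delta$. It shows that the roots $\lambda$ of $p(\xi_j+t_j(z,\lambda))$ are simple for $z$ in a fixed small ball around $z_0$. Hence $\lambda_j$ extends to a holomorphic root $g_j(z)$ on this ball. By \eqref{eq:cone} applied to $p$, the graph of $g_j$ cannot leave any given thin tube around the graph of $g$ once $j$ is large. So $g_j\to g$ uniformly. In particular, $h_j=o(|t_j|)$.

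Put $\xi_j':=\xi_j+t_j(z_0,\re\lambda_j)$. The sequence $(\xi_j',h_j)$ is allowed, and we may assume that it defines a limit polynomial $Q'\in\cL$. For each $z\in\C^{n-1}$ and large $j$, the variety $(V-\xi_j')/h_j$ contains the point
\[
\Bigl(z,\ \frac{t_j}{h_j}\bigl(g_j(z_0+h_jz/t_j)-\re\lambda_j\bigr)\Bigr).
\]
Along a subsequence, these points tend to $(z,\pm i+dg(z_0)z)$. Thus $V(Q')$ contains a hyperplane without real points, which contradicts \ref{dense}.
\end{proof}

It follows that $v_j(t)\le cM_j=o(y_j)$ for real $t$ in the annulus. We enlarge $\Lambda$ so that $v_j\le\mu_j(R_j)$ on the outer circle. If $s\gg r$, then $v_j\le\mu_j(s_j)$ on the inner circle. On the upper half of the annulus, the maximum principle gives
\[
v_j(t)\le\mu_j(R_j)\,\omega(\Lambda t/R_j)+\mu_j(s_j)\,\omega(-\Lambda r_j/t)+o(y_j),
\]
and likewise on the lower half. By \eqref{eq:omega} and \eqref{eq:jump},
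\begin{equation}\label{eq:annulus}
v_j(t)\le C|t|+C\mu_j(s_j)\frac{r_j}{|t|}\qquad\text{for }\Lambda r_j\le|t|\le R_j/\Lambda.
\end{equation}

\subsection{From generic lines to the whole cone}

\begin{proof}[Proof of Proposition~\ref{prop:A}]
By \eqref{eq:jump}, there is a scale $r'$ with $r\ll r'\ll R$ and $\mu_j(r_j')/r_j'\to\infty$. Choose $s_j\in[r_j',R_j]$ at which $\mu_j(s)/s$ is at least half of its supremum on this interval. Then $\mu_j(s_j)/s_j\to\infty$. Since $\mu_j(s_j)=O(R_j)$, we get $r\ll s\ll R$. Moreover,
\begin{equation}\label{eq:doubling}
\mu_j(Ts_j)\le2T\mu_j(s_j)\qquad\text{for }1\le T\le R_j/s_j.
\end{equation}

Consider the functions $\hat u_j(\zeta):=u_j(\xi_j+s_j\zeta)/\mu_j(s_j)$ on the varieties $V_j=(V-\xi_j)/s_j$, which converge to $V(Q)$. For $(z,\lambda)\in X$, let $U_j(z,\lambda)$ be the maximum of $\hat u_j(z,\lambda')$ over the cluster of roots $\lambda'$ that tend to $\lambda$. Put
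\[
W_j(\zeta):=\max_{|\tau|=1}U_j(\tau\zeta).
\]
By Lemma~\ref{lem:psh}(1), $W_j$ is defined and psh on any given relatively compact open subset of $X$ for large $j$. Let $W$ be the upper semicontinuous regularisation of $\limsup W_j$. It is psh on $X$ and invariant under the unit circle. By \eqref{eq:doubling},
\[
0\le W(\zeta)\le2\max(1,|\zeta|).
\]

We claim that $W=0$. By \eqref{eq:annulus} with $|t|=s_j$, we have $W_j(x)\to0$ for every real $x\in X$. By \cite[Theorem 7.1]{BT82}, $W=\limsup W_j$ outside a pluripolar set. Hence, for all real $x\in X$ outside a pluripolar set, $W(lx)=0$ for every positive integer $l$.

Kiselman's minimum principle \cite{Kis78} says that if a psh function of $(\zeta,w)$ is independent of $\im w$, then its infimum over $\re w>0$ is psh in $\zeta$. So for $\eps>0$, the function
\[
\zeta\mapsto\inf_{T>1}\bigl(W(T\zeta)-\eps\log T\bigr)
\]
is psh on $X$. It equals $-\infty$ on a non-pluripolar subset of each component, hence everywhere. Now $W(T\zeta)$ is a convex function of $\log T$, and $\eps$ is arbitrary, so this convex function is non-increasing. Therefore $W\le2$. A bounded psh function on a smooth irreducible quasi-projective variety extends to a smooth compactification, and so is constant. This proves the claim.

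Finally, choose $L>1$ exceeding $|\lambda|$ for all zeros $(z,\lambda)$ of $Q$ with $|z|\le2$. For large $j$, the functions
\[
z\mapsto\max\{\hat u_j(z,\lambda):(z,\lambda)\in V_j,\ |\lambda|<L\}
\]
are psh, non-negative and uniformly bounded on $|z|<2$. By the claim, they tend to $0$ on $G$, which has full measure. By dominated convergence and the sub-mean value inequality, they tend to $0$ uniformly on $|z|\le1$. But the maximum of $\hat u_j$ on the unit ball is $1$. This contradiction rules out \eqref{eq:jump}.
\end{proof}

\section{The sharp estimate along tangent normals}\label{sec:B}

We now come to the estimate which sees the boundary of $\Omega$.

\begin{proposition}\label{prop:B}
If every $Q\in\cL$ is $\Omega$-admissible, then \ref{B} holds.
\end{proposition}

\subsection{Reduction to plane curves}
Suppose that \ref{B} fails for some $\eps>0$. Then there are test functions $u_j$ of size $(1/j,M_j)$ and points $\zeta_j=\xi_j+iy_jN_j\in V$, with $N_j\in\cN$, such that
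\[
u_j(\zeta_j)>(H_K(N_j)+\eps)y_j+jM_j^3.
\]
This forces $y_j>0$ and $M_j^2=o(y_j)$, so Lemma~\ref{lem:setup} applies. We may assume that $N_j\to N$. Apply Lemma~\ref{lem:chain} to $p$, and choose a real vector $e$ at which no limit form of $p$ vanishes. Define
\[
\Gamma_j:=\{(t,\lambda)\in\C^2:\xi_j+tN_j+\lambda e\in V\},\qquad
w_j(t,\lambda):=u_j(\xi_j+tN_j+\lambda e)-H_K(N_j)\im t.
\]
Proposition~\ref{prop:A} gives
\begin{equation}\label{eq:rough}
w_j(t,\lambda)\le C(|\im t|+|\im\lambda|)+o(y_j)\qquad\text{uniformly on }\Gamma_j.
\end{equation}

\begin{definition}
A scale $r$ of the chain is \textbf{good} if $\limsup w_j(t_j,\lambda_j)/r_j\le0$ for all points $(t_j,\lambda_j)\in\Gamma_j$, given along any subsequence, such that
\[
t_j=O(r_j),\qquad\im t_j\ge0,\qquad\lambda_j=o(r_j).
\]
\end{definition}

The scale $\rho$ is good by \eqref{eq:top}. The scale $y$ is not, since $w_j(iy_j,0)>\eps y_j$. So there are consecutive scales $r\ll R$ such that $R$ is good and $r$ is not. We fix them, and reach a contradiction by showing that $r$ is good.

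Let $Q$ be the dominant form of $p$ between $r$ and $R$, and let $k$ be its degree. We write $Q_j$ for the form $F_{j,k}$ of \eqref{eq:cone}, so that $Q_j\to Q$. We may pass to a subsequence along which $r$ is still not good and the limits
\[
q^r(t,\lambda):=\lim p^{\xi_j,r_j}(tN_j+\lambda e),\qquad
q^R(t,\lambda):=\lim p^{\xi_j,R_j}(tN_j+\lambda e)
\]
exist and come from elements of $\cL$. The homogeneous parts of those elements are multiples of limit forms, so $q^r$ and $q^R$ are non-zero by the choice of $e$. By \ref{rooted} and Remark~\ref{rem:hurwitz}, both satisfy the hypothesis of Lemma~\ref{lem:hyp}.

\subsection{Slopes are almost real}
It would not be enough to know that the slopes $\lambda/t$ on $\Gamma_j$ become real in the limit, because the interval from $r_j$ to $R_j$ may be arbitrarily long. We need a rate.

\begin{lemma}\label{lem:slopes}
There is $a\in(0,1)$ such that for large $j$, if $(t,\theta t)\in\Gamma_j$ with $|\theta|\le1$ and $r_j\le|t|\le R_j$, then
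\[
|\im\theta|\le C\Bigl(\frac{r_j}{|t|}+\frac{|t|}{R_j}\Bigr)^a.
\]
\end{lemma}
\begin{proof}
Put $s_j:=\sqrt{r_jR_j}$ and $\sigma_j:=\sqrt{r_j/R_j}$. By \eqref{eq:cone}, $\|p^{\xi_j,s_j}-Q_j\|=O(\sigma_j)$. For large $j$, we have $s_j\le\sigma_j$ in the analytic case, and $1/s_j\le\sigma_j$ in the smooth case. So Lemma~\ref{lem:loj} provides $L_j\in\cL$ and $b\in(0,1)$ with
\[
\|L_j-Q_j\|=O(\sigma_j^b).
\]
The polynomial $\ell_j(\theta):=\theta^mL_j(e+N_j/\theta)$ has degree $m$ and leading coefficient $L_j(e)\to Q(e)\ne0$. By \ref{rooted}, its zeros are real. Hence $|\im\theta|^m\le C|\ell_j(\theta)|$.

On the other hand, $\ell_j(\theta)=\theta^{m-k}Q_j(N_j+\theta e)+O(\sigma_j^b)$ for $|\theta|\le1$. If $(t,\theta t)\in\Gamma_j$, then \eqref{eq:cone} gives $Q_j(N_j+\theta e)=O(r_j/|t|+|t|/R_j)$. Since $\sigma_j\le r_j/|t|+|t|/R_j$, the lemma follows with $a=b/m$.
\end{proof}

\subsection{Crossing the conical interval}
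Choose $\eta\in(0,1)$ such that $Q(N+\theta e)\ne0$ for $0<|\theta|\le\eta$. Put
\[
v_j(t):=\max\{w_j(t,\lambda):(t,\lambda)\in\Gamma_j,\ |\lambda|<\eta|t|\}.
\]
By \eqref{eq:cone} and Lemma~\ref{lem:psh}(1), there is $\Lambda\geq1$ such that $v_j$ is subharmonic near the annulus $\Lambda r_j\le|t|\le R_j/\Lambda$ for large $j$.

\begin{lemma}\label{lem:sublinear}
There is $C$ such that for every $T\ge\Lambda$,
\[
\limsup_{j\to\infty}\ \max_{|\tau|=T,\ \im\tau\ge0}\ \frac{v_j(r_j\tau)}{r_j}\le CT^{1-a}.
\]
\end{lemma}
\begin{proof}
Let $\gamma>0$ be small. We bound $v_j$ on the boundary of the half-annulus $\Lambda r_j\le|t|\le\gamma R_j$, $\im t\ge0$. The constants $C$ below do not depend on $\gamma$.

On the inner semicircle, $v_j\le Cr_j$ by \eqref{eq:rough}. On the two real segments, \eqref{eq:rough} and Lemma~\ref{lem:slopes} give
\[
v_j(t)\le C\bigl(r_j^a|t|^{1-a}+R_j^{-a}|t|^{1+a}\bigr).
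\]

For the outer semicircle, write $q^R=\lambda^\kappa q_1$ as in Lemma~\ref{lem:hyp}. The lowest homogeneous part of $q^R$ is a multiple of $Q(tN+\lambda e)$. By that lemma and the choice of $\eta$, the lowest homogeneous part of $q_1$ has no zero with $t\ne0$ and $|\lambda|\le\eta|t|$. So if $\gamma$ is small, $q_1$ has no zero with $|t|=\gamma$ and $|\lambda|\le\eta\gamma$. Hence the points which define $v_j(t)$ for $|t|=\gamma R_j$ have $\lambda=o(R_j)$, uniformly in $t$. As $R$ is good, $v_j\le o(R_j)$ on the outer semicircle.

Now consider the harmonic functions
\[
h_1(t):=r_j^a\re\,(-it)^{1-a},\qquad h_2(t):=C_a\gamma^a\im t-R_j^{-a}\re\,(-it)^{1+a}
\]
on the upper half-plane. Put $c:=\sin(\pi a/2)>0$. Then $h_1\ge c\,r_j^a|t|^{1-a}$ throughout, and $h_2=c\,R_j^{-a}|t|^{1+a}$ on the real axis. We choose $C_a$ so that $C_a\cos\phi\ge\cos((1+a)\phi)$ for $|\phi|\le\pi/2$; this makes $h_2\ge0$ for $|t|\le\gamma R_j$. The maximum principle yields
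\[
v_j(t)\le C\bigl(h_1(t)+h_2(t)\bigr)+o(R_j)\,\omega\bigl(t/(\gamma R_j)\bigr)
\]
on the half-annulus. Put $t=r_j\tau$ and divide by $r_j$. By \eqref{eq:omega} and $r\ll R$, the upper limit in the statement is at most $CT^{1-a}+C\gamma^aT$. Now let $\gamma\to0$.
\end{proof}

\subsection{Descending to the smaller scale}

\begin{proof}[Proof of Proposition~\ref{prop:B}]
We show that $r$ is good. Let $(t_j,\lambda_j)\in\Gamma_j$ with $\lambda_j=o(r_j)$ and $t_j/r_j\to\tau_0$, where $\im\tau_0\ge0$. If $\tau_0$ is real, then \eqref{eq:rough} gives the required bound. So assume that $\im\tau_0>0$.

Take $T>\max(\Lambda,|\tau_0|)$ and $0<\beta<\im\tau_0$, and let
\[
S:=\{\tau:|\tau|\le T,\ \im\tau\ge\beta\}.
\]
Write $q^r=\lambda^{\kappa'}q_1'$ as in Lemma~\ref{lem:hyp}. The zeros of $q_1'(\cdot,0)$ are real, so $q_1'$ has no zero on $S\times\{|\lambda|\le\eta'\}$ for some $\eta'>0$. For large $j$, the function
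\[
v_j'(\tau):=\frac1{r_j}\max\{w_j(r_j\tau,\lambda):(r_j\tau,\lambda)\in\Gamma_j,\ |\lambda|<\eta'r_j\}
\]
is therefore subharmonic near $S$. Moreover, all the points which define it have $\lambda=o(r_j)$, uniformly on $S$.

On the straight part of $\partial S$, \eqref{eq:rough} gives $v_j'\le C\beta+o(1)$. On the circular part, $v_j'(\tau)\le v_j(r_j\tau)/r_j\le CT^{1-a}+o(1)$ by Lemma~\ref{lem:sublinear}. Hence $v_j'(\tau)\le C\beta+CT^{1-a}\omega(\tau/T)+o(1)$ on $S$, and so
\[
\limsup_{j\to\infty}\frac{w_j(t_j,\lambda_j)}{r_j}\le C\beta+CT^{-a}|\tau_0|.
\]
The constants do not depend on $\beta$ or $T$. Letting $\beta\to0$ and $T\to\infty$ shows that $r$ is good, which is the desired contradiction.
\end{proof}

Propositions~\ref{prop:reduction}, \ref{prop:A} and \ref{prop:B} prove the ``if'' part of Theorem~\ref{thm:PL}.

\section{Admissibility is necessary}\label{sec:nec}

Throughout this section, we assume $\mathrm{PL}(\Omega)$ and fix $Q\in\cL$. We may always enlarge $K'$ so that it contains $K$. We may also translate $\Omega$, since this amounts to adding a linear function of $\im\zeta$ to $u$.

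\subsection{Passing to the limit}

\begin{lemma}\label{lem:local}
Let $K\subset K'$ be as in $\mathrm{PL}(\Omega)$. Let $E\subset\C^n$ be compact, and let $\psi$ be psh on $\C^n$ with $e^\psi$ continuous. Suppose that
\[
\psi<H_K(\im\zeta)\ \text{ on }\partial E,\qquad\psi<0\ \text{ on }V(Q)\cap\R^n\cap E.
\]
Then $\psi\le H_{K'}(\im\zeta)$ on $V(Q)\cap E$.
\end{lemma}
\begin{proof}
Let $f:=\max(\psi-H_K(\im\zeta),0)$ on $E$, extended by $0$. Then $f$ is continuous, and $H_K(\im\zeta)+sf$ is psh on $\C^n$ for $0\le s\le1$. Write $Q=\lim p^{\xi_j,r_j}$ and $V_j=(V-\xi_j)/r_j$. The support of $f$ is compact and misses $V(Q)\cap\R^n$. So for large $j$, the function $|\im\zeta|$ has a positive lower bound on $V_j\cap\operatorname{supp}f$ which is independent of $j$. In particular, $f\le M|\im\zeta|$ on $V_j$ for a fixed $M>0$. Put
\[
u_{j,s}(\zeta):=H_K(\im\zeta)+s\,r_jf\bigl((\zeta-\xi_j)/r_j\bigr).
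\]
We must prove, for $s=1$, that
\begin{equation}\label{eq:s}
H_K(\im\zeta)+sf\le H_{K'}(\im\zeta)\qquad\text{on }V(Q).
\end{equation}

In the analytic case, $u_{j,1}$ satisfies the hypotheses of $\mathrm{PL}(\Omega)$ for large $j$, because $|\xi_j|\to1$ and $r_j\to0$. So \eqref{eq:s} holds on $V_j$, and hence on $V(Q)$.

In the smooth case, we first arrange that $\log(2+|\xi_j|)=o(r_j)$. For this, choose $(\xi,r)$ semialgebraically in a real parameter $j\geq1$, subject to $r>j$ and $\|p^{\xi,r}-Q\|<1/j$; then $|\xi_j|$ grows at most polynomially in $j$. Let $K''\subset\Omega$ be the closed $2\sigma$-neighbourhood of $K'$, for a small $\sigma>0$.

Suppose that \eqref{eq:s} holds for some $s$, as it does for $s=0$. Put $s':=\min(1,s+\sigma/M)$. For large $j$, compactness and the lower bound on $|\im\zeta|$ give
\[
H_K(\im\zeta)+sf\le H_{K'}(\im\zeta)+\sigma|\im\zeta|\qquad\text{on }V_j.
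\]
Thus $u_{j,s'}\le H_{K''}(\im\zeta)$ on $V$. Now $\mathrm{PL}(\Omega)$ gives $u_{j,s'}\le H_{K'}(\im\zeta)+B\log(2+|\zeta|)$ on $V$. Rescaling and letting $j\to\infty$, we obtain \eqref{eq:s} for $s'$. Finitely many steps lead to $s=1$.
\end{proof}

\subsection{Two peak functions}
We write $\zeta\cdot\zeta:=\sum\zeta_l^2$, so that $\re(\zeta\cdot\zeta)=|\re\zeta|^2-|\im\zeta|^2$.

\begin{proposition}\label{prop:nec1}
$Q$ satisfies \ref{dense}.
\end{proposition}
\begin{proof}
Otherwise, some polynomial $g$ vanishes on $V(Q)\cap\R^n$ but not at some $\zeta_0\in V(Q)$. After a translation, $\Omega$ contains a closed ball $K$ of radius $\sigma$ centred at $0$. Let $E:=\{|\zeta|\le T\}$ with $T>|\zeta_0|$, and scale $g$ so that $|g|<1$ on $E$. For $\eps>0$, put
\[
\psi:=\frac{\sigma}{2T}\bigl(T^2-\re(\zeta\cdot\zeta)\bigr)+\eps\log|g|.
\]
On $\partial E$, we have $\psi<\sigma|\im\zeta|^2/T\le H_K(\im\zeta)$. Apply Lemma~\ref{lem:local} at $\zeta_0$ and let $\eps\to0$. This gives
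\[
\frac{\sigma}{2T}\bigl(T^2-\re(\zeta_0\cdot\zeta_0)\bigr)\le H_{K'}(\im\zeta_0),
\]
which is absurd for large $T$.
\end{proof}

\begin{proposition}\label{prop:nec2}
$Q$ satisfies \ref{rooted}.
\end{proposition}
\begin{proof}
Suppose that \ref{rooted} fails for $N\in\cN$. By Proposition~\ref{prop:nec1}, $V(Q)$ is stable under conjugation. So there is a point $\zeta_0=x+iyN\in V(Q)$, with $x$ real and $y>0$, such that $x+\C N\not\subset V(Q)$. Translate $\Omega$ so that $N^\perp$ is its only supporting hyperplane at $0\in\partial\Omega$.

Write $\zeta=x+z+tN$, with $z$ in the complexification of $N^\perp$. Let $T:=2y$ and $E:=\{|z|\le1,\ |t|\le T\}$. Let $g(t)$ be a polynomial whose zeros are exactly the real zeros of $Q(x+tN)$, scaled so that $|g|<1$ for $|t|\le T$. Define
\[
\psi:=\re\,(T+it)^2+\eps\log|g(t)|-\eps\im t-M\re(z\cdot z).
\]
The first term equals $y^2$ at $\zeta_0$. We fix $\eps>0$ so small that $\psi(\zeta_0)>0$, and then take $M$ large.

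At the real zeros of $Q$ with $z=0$, we have $\psi=-\infty$. By compactness, $\psi<0$ on $V(Q)\cap\R^n\cap E$ for large $M$. On the two parts of $\partial E$ we have
\begin{align*}
\re\,(T+it)^2&=2(\im t)^2-2T\im t\le4T\max(-\im t,0)&&\text{if }|t|=T,\\
-\re(z\cdot z)&=2|\im z|^2-1\le2|\im z|-1&&\text{if }|z|=1.
\end{align*}
Also, $-\re(z\cdot z)\le|\im z|$ on $E$. So for large $M$,
\[
\psi<2M|\im z|+4T\max(-\im t,0)-\eps\im t=H_{K_1}(\im\zeta)\qquad\text{on }\partial E,
\]
where $K_1:=\{x'+sN:x'\perp N,\ |x'|\le2M,\ -4T-\eps\le s\le-\eps\}$.

The dilates of $\Omega$ exhaust the open half-space $\langle\cdot,N\rangle<0$, because the supporting hyperplane at $0$ is unique. Hence $K:=\sigma K_1\subset\Omega$ for small $\sigma>0$. Lemma~\ref{lem:local}, applied to $\sigma\psi$, gives
\[
0<\sigma\psi(\zeta_0)\le H_{K'}(yN)<0,
\]
a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{thm:PL}, and with it the proof of the Main Theorem.

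\section{Consequences and comparison with previous criteria}\label{sec:ex}

\subsection{Decidability}

\begin{corollary}
Suppose that $P$ has algebraic coefficients, and that the convex open set $\Omega$ is semialgebraic and defined over the real algebraic numbers. Then both properties in the Main Theorem can be decided by an algorithm.
\end{corollary}
\begin{proof}
Membership in $\cL$, membership in $\cN$ and condition \ref{rooted} are expressed by first-order formulas over $\R$. Condition \ref{dense} says that the real zero set of every non-constant factor of $Q$ has dimension $n-1$. This is first-order too, since the degrees are bounded. Tarski's decision procedure therefore applies.
\end{proof}

\subsection{Examples}

\begin{example}[Multi-affine symbols]\label{ex:multi}
Let $P$ have real coefficients and degree at most $1$ in each variable. Every limit polynomial $Q$ has the same two properties. Its irreducible factors involve disjoint sets of variables, so each is proportional to its conjugate. Each factor thus defines, generically, the graph of a real rational function, and \ref{dense} holds. Condition \ref{rooted} holds for the coordinate directions. Hence both properties in the Main Theorem hold on every product of open intervals, bounded or not.
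\end{example}

\begin{example}[Cayley's operator]
Let $P$ be the determinant on the space of real $k\times k$ matrices, with $k\ge2$. Condition \ref{dense} holds by Example~\ref{ex:multi}. If $N$ has rank one, then every limit polynomial is real and has degree at most $1$ along $N$, so \ref{rooted} holds. If $N$ has larger rank, then for a suitable real matrix $x$, the polynomial $\det(x+tN)$ is a non-zero multiple of $t^2+1$. As $P/\|P\|\in\cL_{\mathrm{sm}}(P)$, we conclude that $\det(\partial_{ij})$ has a continuous linear right inverse on $C^\infty(\Omega)$ if and only if every tangent normal of $\Omega$ has rank one.
\end{example}

\subsection{Comparison}
The closest earlier work is that of Braun, Meise and Taylor. They introduced limit varieties along real curves, derived necessary conditions from them in all dimensions, and obtained characterisations for $\cA(\R^4)$ in \cite{BMT04} and for right inverses on $\R^3$ in \cite{BMT05}. Our limit polynomials are a sequential version of their limit varieties. The need for enough real zeros on every component goes back to \cite{Hor73}; see also \cite{MTV98}. The peak functions of Section~\ref{sec:nec} are variants of those used in these papers.

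Passing from a bound along many complex lines to a bound everywhere, as in Section~\ref{sec:A}, is an idea of Sibony and Wong \cite{SW80}. It was applied to radial Phragm\'en--Lindel\"of estimates in \cite{BMT03}. Using annuli on the intervals of the Newton polygon is what makes our estimate uniform in the centre and in the radius.

For sets with boundary, \cite{MTV90} shows that a right inverse exists on a half-space with non-characteristic normal $N$ exactly when $P$ is hyperbolic with respect to $N$. The corresponding role of hyperbolic localisations in the analytic problem was established in \cite{Lan00}, and locally hyperbolic operators on convex sets were treated in \cite{Zam84}. The passage between a convex set and its tangent half-spaces is studied in \cite{Hor73,MTV90,Lan04}; Proposition~\ref{prop:reduction} is a direct potential-theoretic version of it. Condition \ref{rooted} places no restriction on $N$: it allows the degree of $Q(x+tN)$ in $t$ to drop, and whole lines to lie in $V(Q)$. These lines are the subject of Section~\ref{sec:B}.

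\begin{thebibliography}{MTV98}

\bibitem[BCR98]{BCR98} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BMT03]{BMT03} R.~W.~Braun, R.~Meise and B.~A.~Taylor, \emph{Local radial Phragm\'en--Lindel\"of estimates for plurisubharmonic functions on analytic varieties}, Proc. Amer. Math. Soc. \textbf{131} (2003).

\bibitem[BMT04]{BMT04} R.~W.~Braun, R.~Meise and B.~A.~Taylor, \emph{The geometry of analytic varieties satisfying the local Phragm\'en--Lindel\"of condition and a geometric characterization of the partial differential operators that are surjective on $\cA(\R^4)$}, Trans. Amer. Math. Soc. \textbf{356} (2004).

\bibitem[BMT05]{BMT05} R.~W.~Braun, R.~Meise and B.~A.~Taylor, \emph{Characterization of the linear partial differential equations that admit solution operators on Gevrey classes}, J. Reine Angew. Math. \textbf{588} (2005).

\bibitem[BT82]{BT82} E.~Bedford and B.~A.~Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982).

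\bibitem[DGC71]{DGC71} E.~De Giorgi and L.~Cattabriga, \emph{Una dimostrazione diretta dell'esistenza di soluzioni analitiche nel piano reale di equazioni a derivate parziali a coefficienti costanti}, Boll. Un. Mat. Ital. (4) \textbf{4} (1971).

\bibitem[H\"or73]{Hor73} L.~H\"ormander, \emph{On the existence of real analytic solutions of partial differential equations with constant coefficients}, Invent. Math. \textbf{21} (1973).

\bibitem[Kis78]{Kis78} C.~O.~Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. \textbf{49} (1978).

\bibitem[Lan00]{Lan00} M.~Langenbruch, \emph{Localizations of partial differential operators and surjectivity on real analytic functions}, Studia Math. \textbf{140} (2000).

\bibitem[Lan04]{Lan04} M.~Langenbruch, \emph{Inheritance of surjectivity for partial differential operators on spaces of real analytic functions}, J. Math. Anal. Appl. \textbf{297} (2004).

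\bibitem[MTV90]{MTV90} R.~Meise, B.~A.~Taylor and D.~Vogt, \emph{Characterization of the linear partial differential operators with constant coefficients that admit a continuous linear right inverse}, Ann. Inst. Fourier \textbf{40} (1990).

\bibitem[MTV98]{MTV98} R.~Meise, B.~A.~Taylor and D.~Vogt, \emph{Phragm\'en--Lindel\"of principles on algebraic varieties}, J. Amer. Math. Soc. \textbf{11} (1998).

\bibitem[Pic73]{Pic73} L.~C.~Piccinini, \emph{Non surjectivity of the Cauchy--Riemann operator on the space of the analytic functions on $\R^n$. Generalization to the parabolic operators}, Boll. Un. Mat. Ital. (4) \textbf{7} (1973).

\bibitem[Roc70]{Roc70} R.~T.~Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem[SW80]{SW80} N.~Sibony and P.-M.~Wong, \emph{Some results on global analytic sets}, S\'eminaire Lelong--Skoda, Lecture Notes in Math. \textbf{822}, Springer, 1980.

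\bibitem[Zam84]{Zam84} G.~Zampieri, \emph{Propagation of singularity and existence of real analytic solutions of locally hyperbolic equations}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{31} (1984).

\end{thebibliography}
\end{document}
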